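\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{hypo}{Hypothesis}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\rd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}

\begin{document}
\title{Stochastic acceleration with recollisions:\\ Newton's equation in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A particle on the line moves by Newton's law through a chain of pinned scatterers, which oscillate periodically or quasi-periodically in time with random amplitudes and phases. The particle slows down infinitely often, and whenever it turns around it meets the same scatterers again. We prove that, with high probability for a large random initial velocity, its kinetic energy grows as $t^{2/5}$ and its displacement as $t^{6/5}$. We also identify the scaling limit of the motion as $t\to\infty$. The coupling is fixed and no Markov approximation is made.
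\end{abstract}

\section{Introduction}\label{s:intro}
The purpose of this paper is to prove the power laws of stochastic acceleration for a mechanical system in which recollisions cannot be ruled out. The system is a particle on the real line that obeys
\begin{equation}\label{eq:newton}
\ddot q(t)=-\sum_{i\in\Z}\lambda_i\,\partial_xV\big(q(t)-i,\ \omega t+\phi_i\big),\qquad q(0)=0,\quad \dot q(0)=v_0 .
\end{equation}
The potential $V(x,\phi)$ is smooth and supported in $0\le x\le1$, and $\omega\in\R^m$ is a fixed frequency vector. The couplings $\lambda_i$ and the phases $\phi_i\in\T^m$ are independent random variables. They are drawn once and for all, so the state of the medium at one time determines it at all times.

Aguer, De Bi\`evre, Lafitte and Parris \cite{ADLP} predicted, from simulations and a random walk approximation, that
\begin{equation}\label{eq:conj}
\E\big(\dot q(t)^2\big)\sim t^{2/5},\qquad \E\big(q(t)^2\big)\sim t^{12/5}.
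\end{equation}
The same exponents had been proposed for Gaussian potentials in \cite{GFF,Ros}. Competing claims are reviewed in \cite{ADLP}.

The two closest rigorous results rest on the transience of the speed and on the absence of recollisions. Soret and De Bi\`evre \cite{SDB} replace the $d$-dimensional version of \eqref{eq:newton} by a Markov chain in which every scatterer is new. For $d>5$ they prove that the speed stays between $t^{1/5-\nu}$ and $t^{1/5+\nu}$, up to constants, with high probability. Dolgopyat and Koralov \cite{DK} treat the true dynamics in a static non-gradient force field for $d\ge4$, by showing that the path does not come back close to itself. The weak coupling limits of \cite{KP,DGL,KR} concern $d\geq 2$ and time intervals limited by the coupling constant.

In one dimension both mechanisms fail. The speed returns infinitely often to values of order one, where there is no small parameter. A particle that turns back then crosses all the scatterers it has just left. Nor can we appeal to uniform hyperbolicity, as is done for other deterministic motions in frozen random media \cite{AL,CLS}. We know of no earlier proof of the exponents \eqref{eq:conj} for equation \eqref{eq:newton}.

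We prove these exponents, both along almost every orbit in a large set and for all moments, and we prove a functional limit theorem (Theorem~\ref{thm:main}). No smallness of the potential and no Diophantine condition on $\omega$ are needed. We use the analysis of a single fast collision from \cite{ADLP}. About slow collisions we use little more than Liouville's theorem.

Section~\ref{s:model} contains the main result and some a priori bounds. In Section~\ref{s:strategy} we state a decorrelation estimate (Theorem~\ref{thm:tech}) and explain the method. The estimate is proved in Sections~\ref{s:kick}--\ref{s:tech}. In Section~\ref{s:scaling} we deduce a scaling limit and an ergodicity statement from it, and Section~\ref{s:final} completes the proof. A lemma on the motion of two particles is proved in the Appendix.

\section{The model and the main result}\label{s:model}
We work under the following assumption.

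\begin{hypo}\label{hyp}
$V\in C^\infty(\R\times\T^m)$ vanishes for $x\notin[0,1]$. The $\lambda_i\in[-1,1]$ are identically distributed and not almost surely zero, the $\phi_i$ are uniform on $\T^m=\R^m/\Z^m$, and all these variables are independent. The function
\[
\beta(\phi)=\int_0^1\omega\cdot\nabla_\phi V(x,\phi)\,\rd x
\]
satisfies $\beta(\cdot+\theta)\not\equiv\beta$ for every $\theta\in\T^m\setminus\{0\}$.
\end{hypo}

The condition $\beta\not\equiv0$ is already required in \cite{ADLP}. We ask in addition that $\beta$ have no smaller period than $V$. We put $D^2=\E(\lambda_0^2)\int\beta^2\rd\phi$. The reflections $x\to-x$ and $t\to-t$ lead to models satisfying Hypothesis~\ref{hyp} with the same $D$. So whatever we prove for one direction of space or time also holds for the other.

Let $t_n$, $n\in\Z$, with $t_0=0$, be the successive times at which $q(t)\in\Z$. We call $n$ the \emph{step} and write
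\[
q_n=q(t_n),\qquad v_n=\dot q(t_n),\qquad e_n=\tfrac12v_n|v_n|,\qquad \xi_n=\tfrac13v_n^3,\qquad \tau=t_1 .
\]
The pair $y_n=(t_n,e_n)$ is the \emph{state} of the particle. A particle at rest at an integer is in equilibrium, so $v_0\ne0$ implies $v_n\neq0$. Since the force is bounded, a fast particle crosses a cell $[i,i+1]$ with a bounded change of energy. Hence the velocity varies by at most a constant during any step. Since the force is Lipschitz and vanishes at the integers, a return to the same integer takes a time bounded below. Therefore
\begin{equation}\label{eq:taumin}
\tau\ge c/(1+|v_0|).
\end{equation}

Let $(\Omega,\P)$ be the space of environments $(\lambda_i,\phi_i)_{i\in\Z}$, and set
\[
X=\Omega\times\R,\qquad \mu=\P\otimes|v_0|\,\rd v_0=\P\otimes\rd e_0,\qquad
T\big((\lambda_i,\phi_i)_i,v_0\big)=\big((\lambda_{i+q_1},\phi_{i+q_1}+\omega t_1)_i,v_1\big).
\]
By Liouville's theorem, the flow taken modulo integer translations preserves $\P\otimes\rd q\,\rd v$ on $\Omega\times[0,1)\times\R$. The map $T$ is its first return map to $q=0$, and $\mu$ is the flux measure. The flow tube of the steps with $|v_0|\le K$ lies in $\{|v|\le K+C\}$, so that
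\begin{equation}\label{eq:kac}
\int_{|v_0|\le K}\tau\,\rd\mu\le C(1+K).
\end{equation}
Thus $T$ is defined almost everywhere, is invertible and preserves the infinite measure $\mu$. In a fixed environment, the map that sends the state at one integer to the state at another, a given number of steps later, is injective and area preserving.

To describe the limit, let $\cB$ be a standard Brownian motion started at $0$, and define $\cV$ by
\begin{equation}\label{eq:limit}
\cV\Big(\int_0^u\frac{\rd u'}{D^2|4\cB(u')|^{3/4}}\Big)=\operatorname{sgn}(\cB(u))\,|4\cB(u)|^{1/4}.
\end{equation}
This is the diffusion with generator $\frac{D^2}2\partial_v|v|^{-3}\partial_v$, whose Fokker--Planck equation is studied in \cite{BMWNA}. The process $\frac2{5D}|\cV|^{5/2}$ is a reflecting Bessel process of dimension $2/5$.

\begin{theorem}\label{thm:main}
There are $T$-invariant sets $U_+,U_-\subset X$, either equal or disjoint, on each of which $T$ is conservative and ergodic, such that the following holds with $U=U_+\cup U_-$.
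\begin{itemize}
\item[(i)] There are $C,c>0$ such that, for all $\La\geq1$,
\[
\frac1\La\int_\La^{2\La}\P\big((\cdot,\pm v_0)\notin U_\pm\big)\,\rd v_0\le C\La^{-c}.
\]
\item[(ii)] For almost every point of $U$, every $\nu>0$ and all large $t$,
\[
t^{\frac15-\nu}\le\max_{0\le s\le t}|\dot q(s)|\le t^{\frac15+\nu},\qquad
t^{\frac65-\nu}\le\max_{0\le s\le t}|q(s)|\le t^{\frac65+\nu}.
\]
Moreover $|\dot q(t)|\ge t^{1/5-\nu}$ outside a set of times of density zero.
\item[(iii)] Under any probability measure that is absolutely continuous with respect to $\mu|_{U_\pm}$,
\[
\big(\La^{-6}q(\La^5t),\ \La^{-1}\dot q(\La^5t)\big)_{t\ge0}\ \Longrightarrow\ \Big(\int_0^t\cV_\pm(s)\,\rd s,\ \cV_\pm(t)\Big)_{t\ge0}\qquad(\La\to\infty)
\]
in $C(\R_+,\R^2)$. Here $\cV_\pm=\cV$ if $U_+=U_-$, and $\cV_\pm=\pm|\cV|$ otherwise. In both cases $2|\dot q(t)|^5/(25D^2t)$ converges in law to the Gamma distribution with shape parameter $1/5$.
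\item[(iv)] Let $v_0$ be independent of the environment, with a bounded density of compact support in $\R\setminus\{0\}$, and suppose that $U$ has positive probability. Then for every $p>0$,
\[
\E|\dot q(t)|^p=t^{p/5+o(1)},\qquad \E|q(t)|^p=t^{6p/5+o(1)}\qquad(t\to\infty).
\]
\end{itemize}
\end{theorem}

By (i), part (iv) applies when $v_0$ is uniform on $[\La,2\La]$ with $\La$ large and fixed. The exceptional times in (ii) cannot be removed, since the speed is recurrent. We make no claim about the orbits outside $U$, and we do not remove the $o(1)$ in (iv).

The alternative in (iii) is also needed. Take $\lambda_i=1$ and $V=-\omega\cdot\nabla_\phi\Sigma-\frac12(\partial_x\Sigma)^2$, with $\Sigma(x,\phi)$ smooth and supported in $0\le x\le1$. Hypothesis~\ref{hyp} holds if, for example, $m=1$, $\omega\neq0$ and $\Sigma=w(x)\cos2\pi\phi$ with $\int w\ne0$. The sum of the translates of $\Sigma$ solves the Hamilton--Jacobi equation. Its gradient is then an invariant graph, which prevents $v_n$ from changing sign, so $U_+\ne U_-$. We expect $U_+=U_-$ for generic potentials but do not prove it.

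We now describe a single fast collision. A \emph{test function at scale $\La$} is a function $f(e)=f_0(e/\La^2)$ with $f_0\in C^\infty(\R)$ and $f_0'$ compactly supported in $\R\setminus\{0\}$. Constants may depend on a compact set containing this support and on bounds for the derivatives of $f_0$. We set
\[
\cA f=\frac{D^2}4\Big(\frac{f'}{|e|}\Big)',\qquad \Pi f(e)=\E\big(f(e_1)\mid e_0=e\big).
\]

\begin{lemma}\label{lem:one}
There is $v_*$ such that a particle entering a cell with parameters $(\lambda,\phi)$ at time $t$, with speed $1/\eps\ge v_*$, crosses it with
\begin{equation}\label{eq:one}
\Delta|\xi|=\lambda\beta(\psi)+\eps R_1(\eps,\psi,\lambda),\qquad
\Delta t=\eps+\eps^3R_2(\eps,\psi,\lambda),\qquad\psi=\omega t+\phi .
\end{equation}
The functions $R_1,R_2$ depend on the direction of motion and are smooth up to $\eps=0$. Moreover, for test functions $f$ at a large scale $\La$,
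\begin{equation}\label{eq:drift}
\E\,\Delta|\xi|=-\tfrac12D^2\eps^3+O(\eps^4),\qquad
\Pi f-f=\cA f+O(\La^{-7})\1_{|e|\le C\La^2}.
\end{equation}
\end{lemma}

\begin{proof}
Consider motion to the right. Let $s(x)$ be the elapsed time and $k(x)$ the gain in kinetic energy at $x\in[0,1]$. Then
\[
s'=\eps(1+2\eps^2k)^{-1/2},\qquad k'=-\lambda\partial_xV(x,\psi+\omega s),\qquad s(0)=k(0)=0 .
\]
This system is smooth up to $\eps=0$, and $(k+\lambda V)'=\lambda(\omega\cdot\nabla_\phi V)s'$. Hence $s(1)=\eps+O(\eps^3)$ and $k=k(1)=\eps\lambda\beta(\psi)+O(\eps^2)$. Since $\Delta\xi=k/\eps+\eps k^2/2+O(\eps^6)$, we get \eqref{eq:one}. By \cite[Theorem 4.1]{ADLP} with $d=1$,
\[
\E k=-D^2\eps^4+O(\eps^5),\qquad \E k^2=D^2\eps^2+O(\eps^3).
\]
Taylor's formula now gives \eqref{eq:drift}.
\end{proof}

Until its speed first drops below $v_*$, the particle meets only new scatterers, and $\xi_n$ is a Markov chain. It is the chain of \cite{SDB}, with their parameter $\gamma$ equal to $-\frac16$. For $v_*$ large, $|\xi_n|$ is up to that moment a supermartingale, with bounded increments whose variance is bounded below. So almost every orbit reaches the set $\{|v_0|\le v_*\}$, which has finite measure. By Maharam's recurrence theorem \cite{Aar}, $T$ is conservative.

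Beyond that moment, the invariance of $\mu$ gives an a priori bound. Let $\xi^K$ be $\xi$ truncated at $\pm K$.

\begin{lemma}\label{lem:apriori}
For $p>2$, $n\ge1$ and $K\ge\sqrt n$,
\[
\int\max_{|j|\le n}|\xi_j^K-\xi_0^K|^p\,\rd\mu\le C_pK^{2/3}n^{p/2}.
\]
\end{lemma}

\begin{proof}
If $|\xi_0|\ge2r$, then $\P(|\xi_n-\xi_0|>r)\le Ce^{-cr^2/n}$. This is trivial unless $r/\sqrt n$ is large. In that case it is Azuma's inequality for the chain stopped on leaving $[\xi_0-r,\xi_0+r]$, whose accumulated drift is at most $Cn/r\le r/2$.

On the event $|\xi_n|\le|\xi_0|$, the inequality $|\xi_n-\xi_0|>4r$ forces $|\xi_0|>2r$. So the expectation of $|\xi_n^K-\xi_0^K|^p$ on this event is at most $C_pn^{p/2}$. There is an extra factor $e^{-c\xi_0^2/n}$ if $|\xi_0|>2K$. Integrate against $\rd e_0=c|\xi_0|^{-1/3}\rd\xi_0$, and treat the event $|\xi_n|>|\xi_0|$ by starting at step $n$ and reversing time. This gives the bound without the maximum. Dyadic chaining in $L^p(\mu)$, which converges because $p>2$, completes the proof.
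\end{proof}

Chebyshev's inequality yields, for $K\ge\sqrt n$,
\begin{equation}\label{eq:supp}
\mu\Big(\min_{|j|\le n}|\xi_j|\le K\Big)\le CK^{2/3},\qquad
\mu\Big(|\xi_0|\le K,\ \max_{|j|\le n}|\xi_j|\ge2K\Big)\le C_pK^{2/3}\Big(\frac n{K^2}\Big)^{p/2}.
\end{equation}
Taking $K=Cn^6$ and $p$ large, we also see that for all $\epsilon,A>0$,
\begin{equation}\label{eq:holder}
|\xi_i-\xi_j|\le n^\epsilon|i-j|^{1/2}\qquad(|i|,|j|\le n)
\end{equation}
holds on $\{|v_0|\le n^2\}$ outside a set of measure $O(n^{-A})$.

\section{Strategy of the proof}\label{s:strategy}
A speed of order $\La$ changes appreciably in about $\La^6$ steps, which take a time of order $\La^5$. For a test function $f$ at scale $\La$, put
\[
M_n=f(e_n)-f(e_0)-\sum_{j=0}^{n-1}(\Pi f-f)(e_j).
\]
The increments of $M_n$ are $O(\La^{-3})$, and $|M_n|\le C(1+n\La^{-6})$. In the Markov approximation $M_n$ would be a martingale. Our main technical result says that it is nearly one for the true dynamics, for somewhat more than $\La^6$ steps.

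\begin{theorem}\label{thm:tech}
There is $a>0$ with the following property. Let $\La$ be large and $N=\lfloor\La^{6+a}\rfloor$. Let $F$ be a function of $(v_{-N},\dots,v_0)$ with $|F|\le1$, which changes by at most $\La^{-1/2}$ when all its arguments are changed by at most $1$. Then
\[
\Big|\int F\,M_n\,\rd\mu\Big|\le C\La^{2-12a}\qquad(0\le n\le N).
\]
\end{theorem}

The speeds of order $\La$ have measure of order $\La^2$, so the gain is a power of $\La$.

The difficulty is that one passage of the particle may reveal the scatterers completely. We therefore record only the states in which the particle enters and leaves a certain block of cells, and use the randomness that remains inside the block. If the velocities of the successive entries are well separated, adding a tiny kick at one exit hardly changes the law of the orbit (Section~\ref{s:kick}). Two copies of the orbit with different kicks decorrelate, so averaging over the kick makes $M_n$ small (Section~\ref{s:res}). It remains to show that the entry velocities are usually separated, that is, that the orbit does not shadow its own past. For this we use the kicks a second time, in a neighbouring region (Section~\ref{s:tech}).

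The errors in Theorem~\ref{thm:tech} are summable over dyadic scales. This allows us to compare an initial law at a fixed energy with initial laws at arbitrarily high energies. That comparison takes the place of the transience used in \cite{DK,SDB}.

Several of the tools are borrowed. Comparing a mechanical orbit with a more random one up to a first bad event is the method of \cite{KP,DGL,DK,LT}. The integration by parts in Section~\ref{s:kick} is a finite-dimensional form of Malliavin's. The change of initial law in Section~\ref{s:final} follows the idea of strong distributional convergence \cite{Aar,Zwe}.

In Sections~\ref{s:kick}--\ref{s:tech} and in the Appendix we write $x\lesssim y$ for $x\le C\La^{ka}y$, where $k$ is an absolute constant. The number $a$ is fixed small enough in terms of these finitely many $k$, and $\La$ is large. A quantity is \emph{negligible} if it is $O(\La^{-A})$ for every $A$. We set
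\[
\ell=\lfloor\La^{3/2}\rfloor,\qquad J=[\La^{1-20a},\La^{1+2a}],
\]
and we say that velocities $v,v'$ \emph{resonate} if $|1/v-1/v'|\le\La^{-5/4}$. Resonating velocities with speeds in $J$ have the same sign.

Two elementary estimates will be used repeatedly. If $|v_0|=1/\eps\in J$, then by \eqref{eq:one}, in every environment,
\begin{equation}\label{eq:straight}
|\xi_i-\xi_0|\le C\ell,\qquad |t_i-t_0-i\eps|\le C\ell^2\eps^4\lesssim\La^{-1}\qquad(0\le i\le\ell).
\end{equation}
Next, let $\Gamma:\R\to\R$ have a bounded primitive and a bounded derivative. Let $\alpha=1/v-1/v'$, where $v,v'$ have speeds in $J$ and do not resonate. Comparison with an integral gives
\begin{equation}\label{eq:osc}
\Big|\sum_{i=1}^k\Gamma(s+i\alpha)\Big|\le C\big(|\alpha|^{-1}+\ell|\alpha|\big)\lesssim\ell\La^{-1/4}\qquad(k\le\ell).
\end{equation}
Since $\beta$ is a derivative in the direction $\omega$, this applies to the correlation functions of $\beta$ and of $\nabla\beta$ along any line of that direction.

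\section{An auxiliary process}\label{s:kick}
A \emph{block} is an interval $B=[x,x+\ell]$ with $x\in\Z$. The orbit \emph{enters} $B$ at step $j$ if $q_j=x$ and $v_j>0$, or if $q_j=x+\ell$ and $v_j<0$. Thus exactly one block is entered at each step. We call $B$ \emph{clean during $[i,j]$} if $q_i$ is not interior to $B$ and the entries at the steps in $[i,j)$ satisfy three conditions: there are at most $\La^{72a}$ of them, their speeds lie in $J$, and no two of their velocities resonate. After each such entry, $B$ is crossed in $\ell$ steps.

Fix $v_0$, a block $B$ and steps $0<j_0\le j_1$. For $\zeta\in\R^2$ with $|\zeta|\le1$, the \emph{kicked orbit} is obtained by replacing the state $y_{j_0}$ by $y_{j_0}+\zeta$ and then following \eqref{eq:newton} again.

\begin{proposition}\label{prop:kick}
Let $G$ be a function of the couplings, of the phases outside $B$, and of the list of those $(j,q_j,y_j)$, $0\le j\le j_1$, for which $q_j$ is not interior to $B$. Suppose that $|G|\le1$, and that $G=0$ unless $B$ is clean during $[0,j_1]$ and the particle exits $B$ at step $j_0$. Let $G_\zeta$ be the value of $G$ on the kicked orbit. Then
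\[
|\E G_\zeta-\E G_0|\le\La^C|\zeta|+\text{a negligible term},
\]
uniformly in $v_0,B,j_0,j_1,G$ and $\zeta$.
\end{proposition}

No continuity of $G$ is assumed. This matters because the motion between two visits to $B$ may be arbitrarily unstable.

\begin{proof}
\emph{Step 1: one crossing.} Fix an entry state with velocity $v$, where $|v|=1/\eps\in J$. By \eqref{eq:one} and \eqref{eq:straight}, in the coordinates $(|\xi|,-t/(\ell\eps^4))$ each collision in $B$ has Jacobian matrix
\[
\begin{pmatrix}1&0\\1/\ell&1\end{pmatrix}+O(\ell\eps^4).
\]
A product of $k\le\ell$ such matrices is the shear with entry $k/\ell$, up to $O(\ell^2\eps^4)$. The derivative of one collision with respect to its phase is $(\lambda\nabla\beta+O(\eps),\,O(1/(\ell\eps)))$.

Number the cells of $B$ from left to right. After a fixed invertible linear change of coordinates, depending only on the direction of motion, the gradient of the exit state with respect to $\phi_i$ is therefore
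\begin{equation}\label{eq:grad}
\lambda_i\binom1{i/\ell}\otimes\nabla\beta(\psi+i\omega/v+\phi_i),
\end{equation}
up to an error $\lesssim\La^{-1/2}$. Here $\psi\in\T^m$ depends only on the entry state. By the chain rule, the first and second derivatives of the exit state with respect to the phases are bounded by $\La^C$.

\emph{Step 2: several prescribed crossings.} Call a list $x=(x_1,\dots,x_r)$ of entry states \emph{admissible} if it satisfies the three conditions in the definition of a clean block. Let $Y^x:(\T^m)^\ell\to\R^{2r}$ give the exit states as functions of the phases in $B$. Divided by $\ell$, the Gram matrix of the vectors \eqref{eq:grad} has entries
\[
\frac1\ell\sum_{i=1}^\ell\lambda_i^2\,(i/\ell)^k\,\nabla\beta(\psi+i\omega/v+\phi_i)\cdot\nabla\beta(\psi'+i\omega/v'+\phi_i),\qquad k=0,1,2 .
\]
Let $\mathcal G$ be the event that these sums are within $\ell^{-1/4}$ of their means for all $\psi,\psi'$ and all $|v|,|v'|\ge1$. Hoeffding's inequality on a net of polynomial size in $(\psi,\psi',1/v,1/v')$ shows that $\P(\mathcal G^c)$ is negligible.

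For two different entries of an admissible list, the means are $\lesssim\La^{-1/4}$, by \eqref{eq:osc} and summation by parts. The means of the diagonal $2\times2$ blocks converge to a fixed positive definite matrix. Since $r\le\La^{72a}$, on $\mathcal G$ the normalized Gram matrix of the true gradients is at least $c$ times the identity. This remains so if each phase is moved by at most $\La^{-1}$.

Now fix the couplings and the phases outside $B$. Let $\mathcal O\subset(\T^m)^\ell$ be the open $\La^{-1}$-neighbourhood, in the supremum norm, of the corresponding section of $\mathcal G$. Choose $\chi\in C_c^\infty(\mathcal O,[0,1])$ equal to $1$ on that section, with $|\nabla\chi|\le\La^C$. For every admissible $x$, the map $Y^x$ is a submersion on $\mathcal O$. Let $\zeta_k\in\R^{2r}$ have $k$-th component $\zeta$ and all other components zero; it is $0$ if $k>r$. The vector field $h=(\nabla Y^x)^*\big(\nabla Y^x(\nabla Y^x)^*\big)^{-1}\zeta_k$ satisfies
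\begin{equation}\label{eq:div}
\nabla Y^x\,h=\zeta_k,\qquad|\operatorname{div}(\chi h)|\le\La^C|\zeta| .
\end{equation}

Let $\sigma^x_y$ be the surface measure on $\{Y^x=y\}\cap\mathcal O$ divided by the Jacobian of $Y^x$. By the coarea formula, $\int\sigma_y^x\,\rd y$ is Haar measure on $\mathcal O$. By the same formula on a fibre,
\begin{equation}\label{eq:fibre}
\sigma^x_y=\int_{\R^2}\sigma^{(x,x')}_{(y,y')}\,\rd y'
\end{equation}
for every $y$ and every admissible extension $(x,x')$ of $x$. The density $p(x,y)=\int\chi\,\rd\sigma^x_y$ is smooth in $y$. Integration by parts and \eqref{eq:div} give
\begin{equation}\label{eq:ibp}
|\zeta_k\cdot\nabla_yp(x,y)|=\Big|\int\operatorname{div}(\chi h)\,\rd\sigma^x_y\Big|\le\La^C|\zeta|\,\sigma^x_y(\mathcal O).
\end{equation}

\emph{Step 3: crossings chosen by the dynamics.} At the cost of a factor $\La^{72a}$, we may assume that $G$ vanishes unless step $j_0$ is the $k$-th exit, for a given $k$. We may then apply the kick at the $k$-th exit, whenever it occurs.

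Record the successive exit states $y=(y_1,\dots,y_r)$, with the kick included. Stop when there is no further entry before step $j_1$, or when the next entry would make the list of entries inadmissible. Each entry state is a measurable function of the preceding exit states, determined by the motion outside $B$. Hence the list $x(y)$ of entries, the stopping rule and the value of $G$ are functions of the record which do not depend on $\zeta$.

Apply \eqref{eq:fibre} successively, each time with the entry state selected by the record so far. This shows that Haar measure on $\mathcal O$ equals
\[
\int\sigma^{x(y)}_{y-\zeta_k}\,\rd y ,
\]
where the integral runs over complete records of all lengths. The measure $\sigma^{x(y)}_{y-\zeta_k}$ is carried by phases whose kicked orbit has record $y$. Using this identity for $s\zeta$, $0\le s\le 1$, together with \eqref{eq:ibp}, we obtain
\begin{align*}
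\Big|\int\chi\,(G_\zeta-G_0)\,\rd\phi\Big|
&\le\int\big|p(x(y),y-\zeta_k)-p(x(y),y)\big|\,\rd y\\
&\le\La^C|\zeta|\int_0^1\!\!\int\sigma^{x(y)}_{y-s\zeta_k}(\mathcal O)\,\rd y\,\rd s\le\La^C|\zeta| .
\end{align*}
Removing $\chi$ and averaging over the remaining variables costs at most $2\P(\mathcal G^c)$.
\end{proof}

\section{Estimates on resonances}\label{s:res}
Start two particles at the same integer, in the same direction and in the same environment, with deterministic states $y=(t,e)$ and $y'=(t',e')$. Let $\mathsf R(y,y')$ be the number of steps $i<\La^6$ at which their velocities resonate, counted before either speed is outside $J$.

\begin{lemma}\label{lem:two}
For every $A$, the integral
\[
\int_{|t'-t|\le\La^A}\P\big(\mathsf R(y,y')>\La^{5.9}\big)\,\rd y'
\]
is negligible, uniformly in $y$.
\end{lemma}

The proof is in the Appendix. We draw a first consequence here. Fix $n\le\La^6$, and let $M(y)$ be the value of $M_n$ for the particle started in state $y$ and stopped when its speed is outside $J$. It is bounded by a constant, and it depends only on $y$ and on the scatterers ahead of the particle.

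\begin{lemma}\label{lem:avg}
Let $A>0$ and $Q=[0,\La^{-A}]^2$, and let $\overline M(y)$ be the average of $M(y+\zeta)$ over $\zeta\in Q$. Then $\E\,\overline M(y)^2\le C_A\La^{-1/10}$, uniformly in $y$.
\end{lemma}

\begin{proof}
Take two starting states in $y+Q$. The two stopped sums are martingales in the filtration generated by the successive cells. Let $\dot f=O(\La^{-3})$ be the derivative of $f$ with respect to $|\xi|$. Until one of the particles is stopped, \eqref{eq:one} shows that the conditional covariance of the $i$-th increments is
\[
\dot f(e_i)\dot f(e_i')\,\Gamma(t_i-t_i')+O(\La^{-7}),\qquad
\Gamma(s)=\E(\lambda_0^2)\int\beta(\phi+\omega s)\beta(\phi)\,\rd\phi .
\]
Afterwards it is zero.

We go through the steps in order. At a resonant step we bound the term by $C\La^{-6}$. At a non-resonant step we group it with the following ones into a window of $\ell$ steps, the last window being possibly shorter. On a window, $\dot f$ changes by $O(\ell\La^{-6})$. So by \eqref{eq:straight} and \eqref{eq:osc} a window contributes $\lesssim\La^{-6}\ell\La^{-1/4}$. There are at most $1+\La^6/\ell$ windows. The total covariance is thus at most $C\La^{-6}\,\E\mathsf R+C\La^{-1/10}$. Average over both starting states and apply Lemma~\ref{lem:two}.
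\end{proof}

\section{Proof of Theorem~\ref{thm:tech}}\label{s:tech}
Fix a constant $K$, and call a speed \emph{of order $\La$} if it lies in $[\La/K,K\La]$. Let $X_\La$ be the set of points of $X$ for which
\[
|v_j|\le\La^{1+a},\qquad|\xi_i-\xi_j|\le\La^a|i-j|^{1/2}\qquad(|i|,|j|\le4N).
\]
Then $\mu(X_\La)\le\La^{2+2a}$. By \eqref{eq:holder}, up to a set of negligible measure, $X_\La$ contains every point with $|v_j|\le K\La$ for some $|j|\le4N$.

Let $L=\lfloor\La^{6-70a}\rfloor$. In this section an \emph{interval} means one of the sets $[kL,(k+1)L]$, $k\in\Z$. A step $j$ is \emph{fast} if $|v_j|\ge\La^{1-10a}$, and \emph{slow} otherwise. On $X_\La$ the motion is monotone, with speeds in $J$, within $3L$ steps of a fast step, because $\La^a\sqrt{3L}\ll\La^{3-30a}$.

A \emph{passage} of an interval is a monotone crossing of it, during the steps $[0,4N]$, which contains a fast step. Two passages are \emph{locked} if their velocities resonate at more than $\La^{5.9}$ integer points of the interval.

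\begin{lemma}\label{lem:lock}
Outside a subset of $X_\La$ of negligible measure, the following holds. Suppose two locked passages of an interval $I$ start at steps $i<j$. Let $B$ be a block, with interior disjoint from $I$, that is crossed between steps $i+L$ and $j$. Then $B$ is not clean during $[i,j]$.
\end{lemma}

\begin{proof}
There are polynomially many choices for $i$, $j$, the position of $B$ relative to $q_i$, and the step $j_0$ at which the crossing of $B$ ends. Fix them. By invariance of $\mu$ we may take $i=0$, so that $I$ consists of the first $L$ cells ahead of the particle. Let $A$ be large. By \eqref{eq:kac}, discarding the orbits with $t_j>\La^A$ costs a measure of at most $C\La^{8-A}$.

Let $G$ be the indicator of the following event: $B$ is clean during $[0,j]$ and is exited at step $j_0$; $q_j=0$ and $|t_j|\le\La^A$; and the particles started in the states $y_0$ and $y_j$ cross $I$ with speeds in $J$ and resonate there at more than $\La^{5.9}$ points. Proposition~\ref{prop:kick} applies to $G$.

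In a fixed environment, the map $\zeta\mapsto y_j$ for the kicked orbit is injective and area preserving on the set where $q_j=0$. Hence, with $Q=[0,\La^{-A}]^2$,
\[
\int_Q\E G_\zeta\,\rd\zeta\le\int_{|t'|\le\La^A}\P\big(\mathsf R(y_0,y')>\La^{5.9}\big)\,\rd y' .
\]
By Lemma~\ref{lem:two} this is negligible, even after division by the area of $Q$. So $\E G_0\le C_A\La^{C-A}$. Integrate over $|v_0|\le\La^{1+a}$ and recall that $A$ is arbitrary.
\end{proof}

\begin{lemma}\label{lem:clean}
There is $j\in[2N,3N)$ with the following property. Among the points with $|v_0|$ of order $\La$, those for which the block entered at step $0$ is not clean during $[-j,\ell]$ have measure at most $C\La^{2-16a}$.
\end{lemma}

\begin{proof}
Take a point of $X_\La$ satisfying the conclusion of Lemma~\ref{lem:lock}, and let $s$ be its number of slow steps in $[0,4N]$. Call an interval \emph{bad} if it contains $q_0$ or $q_{4N}$, or if at least $L/2$ of these slow steps take place in it. There are at most $4+4s/L$ bad intervals.

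In an interval that is not bad, every fast step belongs to a passage, and there are at most $4N/L\le\La^{72a}$ passages. Suppose that no two of those starting before some step $j$ are locked. Then a block of this interval that is not clean during $[0,j]$ either has a slow entry, or is one of at most $\La^{5.9+144a}$ blocks at whose entrance two passages resonate. Each slow step is an entry to only one block. Therefore the interval contains a block that is clean during $[0,j]$.

We claim that if two adjacent intervals are not bad, then neither has locked passages. Otherwise, among the locked pairs in the two intervals, choose one whose second passage starts first. Say it lies in $I$, with starting steps $i<j$, and call the other interval $I'$. If $I'$ lies ahead of $I$, it is crossed during $[i+L,i+2L]$. If it lies behind, it is crossed during $[j-L,j]$. In both cases it is crossed between steps $i+L$ and $j$. By the choice of $j$ and the preceding paragraph, $I'$ contains a block that is clean during $[0,j]$, and hence during $[i,j]$. This contradicts Lemma~\ref{lem:lock}.

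We can now count the blocks that are not clean during $[0,4N]$. At most $C(L+s)$ of them have a slow entry, or meet a bad interval or a neighbour of one. Each of the at most $CN/L$ visited intervals accounts for at most $\La^{5.9+144a}+2\ell$ others, including those that straddle its endpoints. As $a$ is small, the total is at most $C(L+s)$.

After a step at a speed of order $\La$, the motion is monotone for $\La^{6-3a}$ steps. So each block is entered at such a speed at most $C\La^{4a}$ times. The number of steps at which the particle enters, at a speed of order $\La$, a block that is not clean during $[0,4N]$ has therefore integral at most
\[
C\La^{4a}\int_{X_\La}(L+s)\,\rd\mu\le C\La^{4a}\big(L\La^{2+2a}+N\La^{2-20a}\big)\le CN\La^{2-16a},
\]
up to a negligible term. Some step $j\in[2N,3N)$ contributes at most $C\La^{2-16a}$. Shifting by $T^j$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
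Cut $M_n$ into at most $C\La^{4a}$ pieces of length at most $\La^{6-3a}$. By invariance of $\mu$, it suffices to prove the bound $C\La^{2-16a}$ when $n\le\La^{6-3a}$ and $F$ depends on $(v_{-2N},\dots,v_0)$.

Choose $K$ large in terms of the support of $f_0'$. Outside a set of negligible measure, $M_n$ vanishes unless $|v_0|$ is of order $\La$, and in that case $M_n=M(y_\ell)+O(\ell\La^{-3})$. Take $j$ from Lemma~\ref{lem:clean}. Let $\mathcal C$ be the set where $|v_0|$ is of order $\La$ and the block $B$ entered at step $0$ is clean during $[-j,\ell]$. On $\mathcal C$, define $\widetilde F$ by replacing each velocity at a step interior to $B$ by the velocity at the preceding entry. By \eqref{eq:straight} these differ by less than $1$, so $|F-\widetilde F|\le\La^{-1/2}$. Thus
\[
\int FM_n\,\rd\mu=\int_{\mathcal C}\widetilde F\,M(y_\ell)\,\rd\mu+O(\La^{2-16a}).
\]

Take step $-j$ as the initial step; the speed there is at most $\La^7$. For each of the at most $CN$ possible positions of $B$, the last integrand is, up to a constant factor, a function to which Proposition~\ref{prop:kick} applies with $j_0=j_1=j+\ell$. The kick changes $M(y_\ell)$ into $M(y_\ell+\zeta)$ and leaves $\widetilde F\1_{\mathcal C}$ unchanged. Average over $\zeta\in[0,\La^{-A}]^2$. For $A$ large enough, this replaces $M$ by $\overline M$ with a total error $O(1)$.

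Given $v_0$, the state $y_\ell$ is independent of the scatterers beyond $B$. So Lemma~\ref{lem:avg} bounds the integral of $|\overline M(y_\ell)|$, over all points with $|v_0|$ of order $\La$, by $C\La^{2-1/20}$.
\end{proof}

\section{A scaling limit and a zero--one law}\label{s:scaling}
Write $S_ng=\sum_{j=0}^{n-1}g\circ T^j$ and $A_n=S_n/n$. The operators $A_n$ are commuting contractions of $L^1(\mu)$. Fix a smooth probability density $\rho$ supported in $[1,2]$, and define probability densities on $X$ by
\[
g_h^\pm=h^{-1}\rho(\pm e_0/h).
\]

\begin{lemma}\label{lem:L1}
There is $c>0$ such that, for $1\le h\le h'$ and $n\ge h'^3$,
\[
\|A_n(g_h^\pm-g_{h'}^\pm)\|_1\le C(h'^3/n)^c+Ch^{-c}.
\]
\end{lemma}

\begin{proof}
By summing over dyadic scales, it suffices to treat $h=\La^2$ large and $h'\le2h$. The difference $g_h^\pm-g_{h'}^\pm$ has integral zero and is supported on one half-line. So there is a test function $f$ at scale $\La$ with $\cA f=\La^{-4}(g_h^\pm-g_{h'}^\pm)$.

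Let $\La^6\le n\le N$, and cut $M_n$ into at most $Cn\La^{-6}$ pieces of length at most $\La^6$. Each piece is bounded and, by \eqref{eq:supp}, supported on a set of measure at most $C\La^2$. The sum of the pieces preceding a given one, divided by $C\La^a$, is an admissible $F$ in Theorem~\ref{thm:tech}. Indeed, a unit change of velocity changes $f$ by $O(\La^{-1})$ and $\Pi f-f$ by $O(\La^{-7})$. Hence
\[
\|M_n\|_2^2\le Cn\La^{-6}\big(\La^2+\La^{2-11a}\big)\le Cn\La^{-4}.
\]
By \eqref{eq:supp}, both $M_n$ and $f(e_n)-f(e_0)$ are supported on a set of measure at most $Cn^{1/3}$. The Cauchy--Schwarz inequality and \eqref{eq:drift} give
\[
\|A_n(g_h^\pm-g_{h'}^\pm)\|_1\le\frac{C\La^4}n\big(n^{1/3}+n^{2/3}\La^{-2}+n\La^{-5}\big)\le C(\La^6/n)^{1/3}+C/\La .
\]
For $n>N$, split $S_n$ into sums with lengths between $N/3$ and $N$. This gives the bound $C\La^{-a/3}$.
\end{proof}

Let $\nu_\La=g^+_{\La^2}\,\mu$, so that $\nu_\La\le C\La^{-2}\mu$. Let $\cE^\La(s)$ be the linear interpolation of the values $\La^{-2}e_j$ at $s=j\La^{-6}$.

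\begin{lemma}\label{lem:limit}
Under $\nu_\La$ the processes $\cE^\La$ are tight. For any limit point $\cE$, the limits in probability
\[
\cL^\pm(s)=\lim_{\epsilon\to0}\int_0^s\epsilon^{-1}\rho(\pm\cE(s')/\epsilon)\,\rd s'
\]
exist. In the clock $u=2D^2\int_0^s|\cE|$, the process $\cE^2$ is a reflected Brownian motion, with reflection term $\frac{D^2}2(\cL^++\cL^-)$. If $\cL^+=\cL^-$, then $\cE|\cE|$ is a Brownian motion in this clock. If $\cL^-=0$, then $\cE\ge0$.
\end{lemma}

\begin{proof}
Compact containment follows from \eqref{eq:supp}, and the modulus of continuity from Lemma~\ref{lem:apriori} with $p=4$. By invariance of $\mu$, each $\cE(s)$ has a density bounded by $\|\rho\|_\infty$. In particular $\cE$ spends no time at $0$.

Apply Theorem~\ref{thm:tech}, taking for $F$ the initial weight $\rho$ times a smooth compactly supported function of finitely many past values of $\cE^\La$. By \eqref{eq:drift}, $f_0(\cE)-\int\cA f_0(\cE)$ is a martingale for every test function $f_0$ at scale $1$. Applying this also to $f_0^2$ shows that its bracket is $\frac{D^2}2\int f_0'(\cE)^2/|\cE|$. By localization, it suffices that $f_0'$ vanish near $0$.

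Take $f_0=0$ on $\R_-$ and $f_0'(e)=2e\int_0^{e/\epsilon}\rho$ on $\R_+$. Then $\cA f_0=\frac{D^2}2\epsilon^{-1}\rho(\cdot/\epsilon)$ and $|f_0-(e^+)^2|\le4\epsilon^2$. As $\epsilon\to0$ the martingale parts converge, by the formula for the bracket, and hence so do the drift parts. Arguing in the same way on $\R_-$, we find
\[
(\cE^\pm)^2=\cE^\pm(0)^2+\mathcal M^\pm+\tfrac{D^2}2\cL^\pm .
\]
Here $\cE^\pm$ are the positive and negative parts of $\cE$. The $\mathcal M^\pm$ are orthogonal continuous local martingales with brackets $2D^2\int\cE^\pm$. The $\cL^\pm$ are continuous and increase only on $\{\cE=0\}$.

The clock $u$ is strictly increasing. It also tends to infinity: otherwise $\cE^2$ would converge by Skorokhod's lemma, necessarily to $0$, contradicting the bound on the densities. The assertions now follow from the Dambis--Dubins--Schwarz theorem and Skorokhod's lemma \cite{RY}. For the last one, note that a non-negative local martingale started at $0$ vanishes.
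\end{proof}

Since $\rd s=\rd u/(2D^2|\cE|)$ and no time is spent at $0$, the law of $(|\cE|,\cL^++\cL^-)$ is the same for all limit points.

For an invariant set $W$ we have $\int_WA_ng\,\rd\mu=\int_Wg\,\rd\mu$. Letting $n\to\infty$ in Lemma~\ref{lem:L1}, we obtain probability measures $\pi_\pm$ on the invariant $\sigma$-algebra such that
\begin{equation}\label{eq:pi}
\sup_W\Big|\int_Wg_h^\pm\,\rd\mu-\pi_\pm(W)\Big|\le Ch^{-c}.
\end{equation}

\begin{proposition}\label{prop:01}
The measures $\pi_\pm$ take only the values $0$ and $1$.
\end{proposition}

\begin{proof}
We treat $\pi_+$. We shall show that, under $\nu_\La$, membership in $W$ can be guessed from the scatterers on the right of the origin, and also from those on the left. Fix $\eta>0$ and put $g_h=g_h^++g_h^-$. Let $\sigma$ be the first step at which $e_j\le\La^2/2$.

\emph{Step 1: the guesses.} Given $K$ and $r$, let $\mathcal J$ be the set of steps $j\in(\sigma,\sigma+K\La^6]$ that precede the first return to $q_\sigma$ and satisfy $q_j>q_\sigma+r$. We claim that there are $K,c_0,h>0$ such that, for every $r$ and all large $\La$,
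\begin{equation}\label{eq:votes}
\nu_\La\Big(\sigma\le K\La^6,\ \sum_{j\in\mathcal J}g_h\circ T^j\ge c_0\La^4\Big)\ge1-\eta .
\end{equation}

For a limit point $\cE$, let $s_1<s_0<\infty$ be the hitting times of $\frac14$ and of $0$. By Lemma~\ref{lem:limit}, $\cL^++\cL^-$ is positive immediately after $s_0$. Choose $K$, $c_0$ and a finite set of times in $(0,K]$ such that, with probability larger than $1-\eta/2$, one of these times $s$ satisfies
\[
s_0<s<2s_0-s_1,\qquad(\cL^++\cL^-)(s)>2c_0 .
\]
Along paths converging to $\cE$ we have $\sigma\le s_1\La^6$ eventually, and the particle moves to the right, at high energy, until step $(s_0-o(1))\La^6$. It moves by at most one unit per step. So every $j\le s\La^6$ with $g_h\circ T^j\ne0$ belongs to $\mathcal J$. By Lemma~\ref{lem:L1},
\begin{equation}\label{eq:loc}
\int\La^{-4}\big|S_{\lfloor s\La^6\rfloor}(g_h-g_{\epsilon\La^2})\big|\,\rd\nu_\La\le Cs\big((\epsilon^3/s)^c+h^{-c}\big).
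\end{equation}
Moreover $\La^{-4}S_{\lfloor s\La^6\rfloor}g_{\epsilon\La^2}$ tends to $(\cL^++\cL^-)(s)$ as $\La\to\infty$ and then $\epsilon\to0$. Taking $h$ large proves \eqref{eq:votes}.

Choose $r$ and a set $W'$, depending only on $v_0$ and on the cells with $|i|\le r$, such that $\int|\1_W-\1_{W'}|g_h\,\rd\mu\le\eta'$. Let $\mathsf G_+$ be the indicator of
\[
\sum_{j\in\mathcal J}(g_h\1_{W'})\circ T^j>\frac12\sum_{j\in\mathcal J}g_h\circ T^j .
\]
On the event in \eqref{eq:votes}, $\mathsf G_+\ne\1_W$ implies that the sum of $(g_h|\1_W-\1_{W'}|)\circ T^j$ over $j\le2K\La^6$ is at least $c_0\La^4/2$. That sum has mean at most $CK\La^4\eta'$. For $\eta'$ small we get $\nu_\La(\mathsf G_+\ne\1_W)\le2\eta$. Reversing time gives a guess $\mathsf G_-$ with the same accuracy.

Given $v_0$, the two guesses depend on disjoint half-lines of scatterers, so they are independent. Furthermore, $\mathsf G_+$ depends only on $v_\sigma$ and on the scatterers to the right of $q_\sigma$, seen at time $t_\sigma$. These have their original law and are independent of $(v_0,v_\sigma)$.

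\emph{Step 2: the initial velocity is forgotten.} We show that the laws of $v_\sigma$ for any two initial energies in $[\La^2,2\La^2]$ differ by $o(1)$ in total variation. This concerns only the Markov chain.

Let $\lambda\ne0$ be in the support of $\lambda_0$. The function $\lambda\beta$ takes both signs, so by Sard's theorem it attains two regular values $\pm x$. By \eqref{eq:one} and the implicit function theorem, for all large $\xi$ the law of one increment dominates a fixed multiple of Lebesgue measure near $x$ and near $-x$. The same then holds for two steps near $0$, and for a suitable fixed number of steps on any given bounded interval.

Run the higher of two chains until it is within a bounded distance of the lower one. This happens almost surely, by recurrence. In a bounded number of further steps, the two can be brought to the same value with probability at least $c>0$. If this fails, repeat. Each attempt lowers the minimum of the two values by at most a constant, so there are at least $c\La^3$ attempts before the level $\La^2/2$ is reached. This proves the assertion.

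Hence $\E(\mathsf G_+\mid v_0)$ is constant up to $o(1)$, and the covariance of $\mathsf G_+$ and $\mathsf G_-$ tends to $0$. Since $\nu_\La(W)\to\pi_+(W)$ and $\eta$ is arbitrary, $\pi_+(W)=\pi_+(W)^2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{s:final}
(i) By \eqref{eq:pi}, $\pi_\pm$ is absolutely continuous with respect to $\mu$. So there is an invariant set $U_\pm$ with $\pi_\pm(U_\pm)=1$ that is minimal modulo $\mu$. If $W\subset U_\pm$ is invariant, then by Proposition~\ref{prop:01} either $W$ or $U_\pm\setminus W$ has full $\pi_\pm$-measure, and the other set is $\mu$-null. Thus $T$ is ergodic on $U_\pm$, and the two sets are equal or disjoint. By \eqref{eq:pi},
\begin{equation}\label{eq:dense}
\int_{X\setminus U_\pm}g_h^\pm\,\rd\mu\le Ch^{-c}.
\end{equation}
Using a bounded number of values of $h$ comparable to $\La^2$ gives (i).

\medskip\noindent
(ii) We work on $U_+$, and $o(1)$ refers to a fixed typical orbit. By the Borel--Cantelli lemma, for each $\epsilon$ the bound \eqref{eq:holder} holds for all large $n$. Hence $\max_{0\le j\le n}|v_j|\le n^{1/6+o(1)}$. By \eqref{eq:taumin}, the number $n(t)$ of steps begun by time $t$ is then at most $t^{6/5+o(1)}$. This gives both upper bounds.

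For the lower bounds we first prove that, for every non-negative $g\in L^1(\mu)$,
\begin{equation}\label{eq:occup}
S_ng\le n^{2/3+o(1)}\qquad\text{almost everywhere on }U_+ .
\end{equation}
By Hopf's ratio ergodic theorem \cite{Aar}, it suffices to find, for each small $\epsilon>0$, one $g$ with $\int_{U_+}g\,\rd\mu>0$ and $S_ng=O(n^{2/3+\epsilon})$. Let $h_k=2^kh_0$, $n_k=\lceil h_k^{3+\epsilon}\rceil$, $g=g_{h_0}^+$ and
\[
H=\sum_{k\ge0}\big|A_{n_k}(g^+_{h_k}-g^+_{h_{k+1}})\big| .
\]
By Lemma~\ref{lem:L1} and \eqref{eq:dense}, $\int H\,\rd\mu<\frac14\int_{U_+}g\,\rd\mu$ if $h_0$ is large.

Given $n$, take the largest $k$ with $n_0+\dots+n_{k-1}\le n$, so that $h_k\geq cn^{1/(3+\epsilon)}$. The operator $A_{n_0}\cdots A_{n_{k-1}}$ is an average of shifts by $0,\dots,n$ steps, and it remains one if a factor is omitted. Apply it to the identity $g=g^+_{h_k}+\sum_{i<k}(g^+_{h_i}-g^+_{h_{i+1}})$, and sum over the steps in $[-2n,n]$. With $\Phi(n)=\sum_{|j|\le n}g\circ T^j$, we obtain
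\[
\Phi(n)\le\frac{Cn}{h_k}+\sum_{|j|\le2n}H\circ T^j\le Cn^{2/3+\epsilon}+\tfrac14\Phi(2n)
\]
for large $n$. The second inequality is the ratio ergodic theorem for $T$ and $T^{-1}$. Since $\Phi(n)\le Cn$, iteration yields $\Phi(n)=O(n^{2/3+\epsilon})$, which proves \eqref{eq:occup}.

Now take $g\in L^1(\mu)$ strictly positive, and let $\tau_k=\tau\1_{|v_0|\le2^k}$. Hopf's maximal inequality and \eqref{eq:kac} give
\[
\int g\,\1\{\exists n:\ S_n\tau_k>k^22^kS_ng\}\,\rd\mu\le Ck^{-2}.
\]
So almost everywhere $S_n\tau_k\le k^22^kS_ng$ for all $n$ and all large $k$. Let $0<\nu<\frac15$. The time spent during $[0,t]$ at speeds below $t^{1/5-\nu}$ is then at most
\[
t^{1/5-\nu+o(1)}\,n(t)^{2/3+o(1)}\le t^{1-\nu+o(1)} .
\]
This proves the statements on the speed. In particular, the speed exceeds $t^{1/5-\nu}$ at some time before $t$. By \eqref{eq:holder}, for small $\nu$ the motion is monotone during the $t^{6/5-7\nu}$ steps preceding that time. This gives the lower bound on the displacement.

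\medskip\noindent
(iii) Let $g$ be a probability density on $U_+$. By ergodicity and the Hahn--Banach theorem, the coboundaries are dense among the functions of integral zero in $L^1(U_+)$. So $A_n$ tends to $0$ strongly on these functions. Compare $g$ with the normalized restriction of $g_h^+$ to $U_+$, use Lemma~\ref{lem:L1} and \eqref{eq:dense}, and let $h\to\infty$. For $\epsilon^3<\delta$ we obtain
\begin{equation}\label{eq:transfer}
\limsup_{\La\to\infty}\big\|A_{\lfloor\delta\La^6\rfloor}(g-g^+_{\epsilon\La^2})\big\|_1\le C(\epsilon^3/\delta)^c .
\end{equation}

We first identify the limit under $\nu_\La$. If $U_+=U_-$, then \eqref{eq:transfer} also holds with $g^-_{\epsilon\La^2}$. Estimating the difference of the two sums as in \eqref{eq:loc} gives $\cL^+=\cL^-$. If the two sets are disjoint, then by \eqref{eq:dense} we have $\nu_\La(U_+)\to1$ and
\[
\int_{U_+}\La^{-4}S_{\lfloor s\La^6\rfloor}g^-_{\epsilon\La^2}\,\rd\nu_\La\le Cs\int_{U_+}g^-_{\epsilon\La^2}\,\rd\mu\longrightarrow0 ,
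\]
so $\cL^-=0$. In both cases Lemma~\ref{lem:limit} determines the law of $\cE$.

Next we return to physical time. By \eqref{eq:kac}, the steps with $|v_j|\le\eta\La$ contribute at most $Cs\eta$ in mean to $\La^{-5}t_{\lfloor s\La^6\rfloor}$. For the other steps we use \eqref{eq:one}. Therefore, jointly with $\cE^\La$,
\[
\La^{-5}t_{\lfloor s\La^6\rfloor}\Longrightarrow\int_0^s(2|\cE|)^{-1/2}\,\rd s' .
\]
With $\cB=\cE|\cE|$ and $\rd u=2D^2|\cE|\,\rd s$, this is the clock in \eqref{eq:limit}. It is continuous, strictly increasing and unbounded. Hence under $\nu_\La$ the process $\La^{-1}\dot q(\La^5t)$ converges to the diffusion $\cV_+$, with initial energy distributed according to $\rho$. Under $g^+_{\epsilon\La^2}\,\mu$ the same holds with the initial energy multiplied by $\epsilon$. As $\epsilon\to0$ this process tends to $\cV_+$ started at $0$, by the strong Markov property at its first zero.

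Finally let $n=\lfloor\delta\La^6\rfloor$. The function $A_ng$ is the density of $T^{-i}z$, where $z$ has density $g$ and $i$ is uniform in $\{0,\dots,n-1\}$. By \eqref{eq:transfer} we can couple $z$ with a point $z'$ of density $g^+_{\epsilon\La^2}$ so that, with probability at least $1-C(\epsilon^3/\delta)^c-o(1)$, we have $z=T^jz'$ for some $|j|<n$. The velocity path of $z$ is then that of $z'$ shifted by the time $t_j(z')$.

Let $\La\to\infty$, then $\epsilon\to0$, then $\delta\to0$. By the convergence just proved and its time reversal, the quantities $\La^{-5}|t_{\pm n}(z')|$ and $\La^{-1}\max_{|j|\le n}|v_j(z')|$ tend to $0$ in probability. So the shift does not affect the limit, and $\La^{-1}\dot q(\La^5t)\Rightarrow\cV_+$ under $g\mu$. The position is obtained by integration. The Gamma law is the one-time marginal of the Bessel process of dimension $2/5$ \cite{RY}.

\medskip\noindent
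(iv) The lower bounds follow from (iii) and Fatou's lemma. For the upper bounds, note that the initial law is at most $C\mu$ and has bounded speeds. If the speed reaches a large value $K$ before time $t$, then by \eqref{eq:taumin} it does so within $CKt$ steps. By \eqref{eq:supp}, for $K\ge t^{1/5+\epsilon}$ and every $r>2$,
\[
\P\Big(\max_{0\le s\le t}|\dot q(s)|\ge K\Big)\le C_rK^2(t/K^5)^{r/2}.
\]
Hence $\E\max_{s\le t}|\dot q(s)|^p\le t^{p/5+o(1)}$. Since $|q(t)|\le t\max_{s\le t}|\dot q(s)|$, the proof is complete. \qed

\appendix
\section{Appendix}
Here we prove Lemma~\ref{lem:two}, for motion to the right. Put
\[
w_i=\xi_i-\xi_i',\qquad\theta_i=\omega(t_i-t_i')\in\T^m,
\]
and let $|\theta|$ be the distance to $0$ in $\T^m$. Fix $A'>0$. Let $\kappa$ be the first step at which a speed is outside $J$, or $|w_i|<\La^{-A'}$, or $i\ge\La^6$. Let $\mathsf R'$ be the number of resonant steps before $\kappa$. We shall prove that, uniformly in the initial states,
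\begin{equation}\label{eq:mean}
\E\,\mathsf R'\le\La^{5.85}\qquad\text{for large }\La .
\end{equation}

This suffices. By the Markov property, $\P(\mathsf R'>3k\La^{5.85})\le2^{-k}$, so $\P(\mathsf R'>\La^{5.9})$ is negligible. If $\mathsf R\ne\mathsf R'$, then at some step $i<\La^6$ the state $y_i'$ lies in a rectangle around $y_i$ of area $C(\La^A+\La^6)\La^{-A'}$. By area preservation, in each environment such initial states $y'$ have area at most $C\La^6(\La^A+\La^6)\La^{-A'}$, and $A'$ is arbitrary.

Let $H=\La^{2.8}$. At a resonant step $|w|\le H$. By Hypothesis~\ref{hyp}, the form $\|\theta\|^2=\E(\lambda_0^2)\int(\theta\cdot\nabla\beta)^2$ is positive definite on $\R^m$, and
\[
\Psi(\theta):=\E(\lambda_0^2)\int\big(\beta(\phi+\theta)-\beta(\phi)\big)^2\rd\phi\ \ge\ c|\theta|^2,\qquad
\Psi(\theta)=\|\theta\|^2(1+O(|\theta|))\ \text{ near }0 .
\]

\paragraph{Step 1: leaving a neighbourhood of the diagonal.}
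Consider a \emph{window} of $\ell_1=\lfloor\La^{2.7}\rfloor$ steps starting at a resonant step before $\kappa$. Throughout the window $|w|\le2H$, and both speeds are $(1+o(1))/\eps$, where $1/\eps$ is the first speed at the start. Put $\delta=\eps^{4/3}$ and $u=-\delta w$. We subtract the equations \eqref{eq:one} for the two particles and use $\rd\eps/\rd\xi=-\eps^4$. With expectations conditional on the past, this gives
\begin{equation}\label{eq:lin}
\begin{gathered}
\Delta\theta=\delta^2\omega\big(u+o(1)(|u|+|\theta|)\big),\qquad
|\Delta u|\le C\delta(|\theta|+|u|),\qquad
|\E\Delta u|\le C\delta^3|u|,\\
\E(\Delta u)^2=\delta^2\Psi(\theta)+o(\delta^2)(|\theta|^2+u^2).
\end{gathered}
\end{equation}
The third estimate uses the fact that the mean increment of $\xi$ depends only on the speed. Near the origin, the corresponding generator is $\mathcal K=u\,\omega\cdot\nabla_\theta+\frac12\|\theta\|^2\partial_u^2$.

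Let $s=\langle\theta,\omega\rangle/\|\omega\|^2$ and $r=\|\theta\|/\|\omega\|\ge|s|$, where $\langle\cdot,\cdot\rangle$ is the inner product of $\|\cdot\|$. Define $b>0$ by $4b^3=\|\omega\|^2$, and set
\[
Z=(u+bs)^2+b^2r^2 .
\]
This is a positive definite quadratic form in $(\theta,u)$. A direct computation gives
\[
\mathcal KZ=2b(u+bs)^2-2b^3s^2+4b^3r^2\ge2bZ,\qquad
\tfrac12\|\theta\|^2(\partial_uZ)^2=8b^3r^2(u+bs)^2\le2bZ^2 .
\]
Therefore $\mathcal KZ^p\ge2b\big(p-p(1-p)\big)Z^p=2bp^2Z^p$ for $0<p<1$. We take $p=1/(100(2A'+3))$.

The function $Z^p$ is homogeneous, and each step has relative size $O(\delta)$. By \eqref{eq:lin} and Taylor's formula, there is thus a constant $r_0>0$ such that
\[
\E\,\Delta Z^p\ge bp^2\delta^2Z^p\ge bp^2\delta^2\La^{-1/100}\qquad\text{while }|\theta|<r_0,\ |u|<r_0,\ |w|\ge\La^{-A'} .
\]
Since $Z^p$ is bounded there, the mean exit time from this region is at most $C\delta^{-2}\La^{1/100}$. This is $o(\ell_1)$, because $\delta^{-2}\lesssim\La^{8/3}$.

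\paragraph{Step 2: separation of the phases.}
Suppose the exit takes place with $\max(|\theta|,|u|)\ge r_0$. The increments of $w$ are bounded and have mean $O(\eps^3)$. By Doob's inequality, if $c_1$ is a small constant, then with probability at least $\frac12$ the variable $u$ changes by less than $r_0/2$ during the next $c_1\delta^{-2}$ steps. Assume that this happens.

If $|u|<r_0$ at the exit, then $|\theta|\ge r_0/2$ during all these steps, provided $c_1$ is small. If $|u|\ge r_0$, then $\theta$ moves monotonically along a straight line of the torus. It does so by comparable steps of size $o(1)$, over a distance bounded below by a constant. Such a line meets $\{|\theta|<r_1\}$ in segments of length at most $2r_1$, separated by gaps of length at least $1-2r_1$. So for a small constant $r_1$, at least half of the steps have $|\theta|\ge r_1$.

We conclude that, with conditional probability at least $\frac13$, either $\kappa$ falls in the window or
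\begin{equation}\label{eq:window}
\sum_{i\text{ in the window}}|\theta_i|^2\ge c\,\delta^{-2}\gtrsim\La^{8/3}.
\end{equation}

\paragraph{Step 3: counting the windows.}
The function $\varphi(w)=\sqrt{w^2+H^2}$ is convex and $1$-Lipschitz, with $\varphi''\ge c/H$ on $[-3H,3H]$. Before $\kappa$ we have $|\E\Delta w|\lesssim\La^{-3}$. When $|w|\le2H$ we also have $\E(\Delta w)^2\ge c|\theta|^2-C\eps^8H^2$. Hence
\[
\E\,\Delta\varphi(w)\ge cH^{-1}|\theta|^2\1_{|w|\le2H}
\]
up to an error $\lesssim\La^{-3}$. Since $\kappa\le\La^6+1$ and $\E|w_\kappa-w_0|\lesssim\La^3$, summation gives
\[
\E\sum_{i<\kappa}|\theta_i|^2\1_{|w_i|\le2H}\lesssim H\La^3=\La^{5.8}.
\]
Cover the resonant steps before $\kappa$ by disjoint windows, each starting at the first resonant step not yet covered. At most one window contains $\kappa$. By \eqref{eq:window}, the expected number of windows is $\lesssim\La^{5.8-8/3}$. Thus $\E\,\mathsf R'\lesssim\ell_1\La^{5.8-8/3}\le\La^{35/6}$, which proves \eqref{eq:mean} for small $a$. \qed

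\end{document}
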